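\documentclass[10pt]{scrartcl}
\usepackage[textwidth=15cm,textheight=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thmmain}}
\newtheorem*{thmB}{Theorem \ref{thmgrowth}}
\newtheorem*{thmC}{Theorem \ref{thmhilbert}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pnum}{\begin{enumerate}[label=\textup{(\roman*)}]}{\end{enumerate}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Bs}{\mathcal{B}^{\mathsf{s}}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
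\newcommand{\one}{\mathbf{1}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\svect}{\mathsf{svect}}
\newcommand{\Cor}{\mathsf{Cor}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\begin{center}
\textbf{\large Invariant Vectors in Logarithmic Conformal Blocks}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Let $\cC$ be a spherical finite tensor category over $\mathbb{C}$, not assumed to be semisimple. We determine, in large genus, all vectors in the spaces of conformal blocks of its Drinfeld center that are fixed by the mapping class group: they are the sums of correlators of infinitesimal families of Lagrangian superalgebras. While the spaces of conformal blocks grow exponentially with the genus, the invariants grow polynomially, and the exponent is the number of moduli of Lagrangian superalgebras. The same bound holds for the cohomology in every degree. The proofs rest on a Hilbert basis theorem for commutative algebras in braided finite tensor categories of characteristic zero.
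\end{abstract}

\tableofcontents

\section{Introduction and summary}

For a finite group $G$, the mapping class group of a closed surface permutes the $G$-bundles on that surface. In large genus the orbits are known: they are classified, up to conjugation, by the holonomy group and a class in its second homology \cite{Liv,DT}. In the language of quantum topology, this describes the invariant vectors in the spaces of conformal blocks for the Drinfeld center of $G$-graded vector spaces.

This article solves the corresponding problem without semisimplicity. M\"uller and Woike \cite{MW} classified the categorified open topological field theories in dimension two. Building on \cite{MSWY}, they showed that the theory of a pivotal finite tensor category $\cC$ produces Lyubashenko's mapping class group representations \cite{Lyu} for the Drinfeld center $Z(\cC)$. These representations contain the correlators of logarithmic conformal field theories, and a correlator has to be fixed by the mapping class group. One therefore wants to know all fixed vectors. If $\cC$ is itself modular, this amounts to finding the commutant of the representations built from $\cC$.

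Invariant vectors have been constructed from Frobenius algebras, in the semisimple case in \cite{FRS,KR} and beyond it in \cite{FS,Wcor}. Fuchs and Schweigert \cite{FS} also classify the systems of invariant vectors that are given on all surfaces at once and are compatible with sewing. A single invariant vector need not belong to such a system, as the unphysical modular invariants in genus one show. For unitary semisimple categories, it was conjectured that in large genus the vectors coming from Lagrangian algebras nevertheless span all invariants, see \cite{DS} and \cite[Section~3.1]{Bar}. Without semisimplicity the problem changes in kind. There is neither positivity nor complete reducibility, and Lagrangian algebras occur in continuous families, so that no finite list of them can account for the invariants.

Let $\cC$ be a finite tensor category over $\mathbb{C}$ \cite{EO} which is spherical in the sense of \cite{DSPS}. Then $\cB=Z(\cC)$ is a modular category \cite{Shi}. Denote by $\bA=\int^{X\in\cB}X^\vee\otimes X$ its canonical coend, and by $\Gamma_g$ the mapping class group of the surface $\Sigma_{g,1}$ of genus $g$ with one boundary component. The \emph{space of conformal blocks} with boundary label $X\in\cB$ is the $\Gamma_g$-representation
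\[
\fF_g(X)=\Hom_\cB(\bA^{\otimes g},X).
\]
The label $X=\one$ gives the closed surface. The labels induced from $\cC$ give the values of the open field theory of $\cC$ \cite[Theorem~4.3]{MW}.

A \emph{Lagrangian superalgebra} is a simple commutative algebra $L$ with trivial twist in $\cB\boxtimes\svect$ whose only local modules are the sums of copies of $L$ and its parity shift. The purely even ones come from exact module categories over $\cC$ \cite{SY2}. A \emph{Lagrangian family} is a flat deformation $\bL$ of such an algebra over a finite-dimensional local supercommutative algebra, together with a morphism $\varphi:\bA\to\bL$ that describes the insertion of a handle (Definition~\ref{deffamily}). This morphism is unique up to a unit of the base. The \emph{correlator} of $\bL$ in genus $g$ is the $g$-fold product
\[
\Cor^\bL_g=\varphi^g:\bA^{\otimes g}\longrightarrow\bL .
\]
Its components are the correlator of the closed fiber and the derivatives of that correlator along the deformation.

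\begin{thmA}[Classification of the invariant vectors]
There is a number $g_0$, depending only on $\cC$, with the following property. For $g\ge g_0$ and every projective $X\in\cB$, the $\Gamma_g$-invariant vectors in $\fF_g(X)$ are exactly the finite sums $\sum_i\ell_i\circ\Cor_g^{\bL_i}$ with Lagrangian families $\bL_i$ and morphisms $\ell_i:\bL_i\to X$.
\end{thmA}

Every object embeds into a projective one, and $\fF_g$ is left exact. The theorem therefore covers all labels, in particular closed surfaces: an invariant vector with label $X$ is one for a projective object containing $X$ that happens to take values in $X$.

Our second result counts the invariants. For a Lagrangian superalgebra over an algebraically closed extension of $\mathbb{C}$, consider the smallest transcendence degree over $\mathbb{C}$ of an algebraically closed field over which it can be defined. The supremum $d(\cC)$ of these numbers is the \emph{number of moduli} of Lagrangian superalgebras.

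\begin{thmB}[Polynomial growth]
For every $q\ge0$ and every projective $X\in\cB$, the dimension of $H^q(\Gamma_g;\fF_g(X))$ agrees for large $g$ with a quasi-polynomial in $g$ of degree at most $d(\cC)$. If $q=0$ and $X$ is a projective generator, the degree is exactly $d(\cC)$.
\end{thmB}

In contrast, $\dim\fF_g(X)$ grows like $\operatorname{FPdim}(\cC)^{2g}$ for a projective generator $X$. The number $d(\cC)$ is positive already for the small quantum group of $\mathfrak{sl}_2$, see Remark~\ref{remexample}.

For the proofs, we assemble the coinvariants of all genera into one commutative algebra $R=\bigoplus_g(\bA^{\otimes g})_{\Gamma_g}$ in the ind-completion of $\cB$. This is modeled on the ring of components of Ellenberg, Venkatesh and Westerland \cite{EVW}. It turns out that $R$ behaves like a homogeneous coordinate ring for the Lagrangian superalgebras: up to rescaling, these correspond exactly to the maximal ideals other than $R_+$ (Proposition~\ref{proppoints}). To pass from the points of $R$ and their infinitesimal neighborhoods back to $R$ itself, we need commutative algebra in a braided category.

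\begin{thmC}[Hilbert basis theorem]
Every finitely generated commutative algebra in the ind-completion of a braided finite tensor category of characteristic zero is Noetherian.
\end{thmC}

For symmetric categories this follows from Deligne's theorem \cite{Del}, and \cite{Ven} treats symmetric fusion categories in positive characteristic. We are not aware of an earlier proof for braided categories, where there is no fiber functor to appeal to. Our argument combines Martindale's central closure \cite{Mar} with the comparison of factorial and exponential growth that Etingof and Penneys \cite{EP} use to prove rigidity.

The method gives no explicit value for $g_0$. We also do not know whether families over non-reduced bases are ever indispensable, and we make no claim about the non-rigid theories of \cite{MW}.

\section{A Hilbert basis theorem for braided categories}

In this section, $\cB$ is any braided finite tensor category over an algebraically closed field $k$ of characteristic zero, with braiding $c$ and projective generator $P$. Algebras and modules live in the ind-completion, and we call them \emph{finite} if they belong to $\cB$. An algebra $R$ with product $m$ is \emph{commutative} if $m\circ c=m$. It is \emph{finitely generated} if it is a quotient of the tensor algebra of a finite object.

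Let $R$ be commutative. Modules are right modules. Every submodule of $R$ is a two-sided ideal, and $IJ=JI$ for all ideals. We call $R\neq0$ \emph{prime} if products of non-zero ideals are non-zero. A module is \emph{finitely generated} if it is a quotient of some $X\otimes R$ with $X$ finite. We call $R$ \emph{Noetherian} if the module $P\otimes R$ is Noetherian; then so are all finitely generated modules. The functor $\Hom(P,-)$ identifies $R$-modules with right modules over the ordinary algebra
\[
\Lambda(R)=\End_R(P\otimes R)=\Hom(P,P\otimes R).
\]
The modules form a monoidal category under $\otimes_R$. A module is \emph{local} if its action is invariant under the double braiding. The local modules form a braided monoidal category. We use the following known result.

\begin{theorem}[\cite{CSZ}, \cite{SY1}]\label{thmexact}
A finite algebra $A$ without non-zero nilpotent ideals is a product of simple algebras, and $P\otimes N$ is projective for every finite $A$-module $N$. If $A$ is simple and commutative, then its finite modules form a finite tensor category, and the local ones form a braided tensor subcategory.
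\end{theorem}

In particular, a finite prime algebra is simple. The next lemma provides a substitute for the field of fractions.

\begin{lemma}\label{lemmaclosure}
Let $R$ be a prime commutative algebra. There are a field $K\supset k$ and a finite commutative algebra $\widehat R$ in $\cB\otimes_kK$ containing $R$ such that
\begin{pnum}
\item $\widehat R=RK$, and for every $a\in K$ there is a non-zero ideal $I\subset R$ with $aI\subset R$;
\item $P\otimes N$ is projective for every finite $\widehat R$-module $N$.
\end{pnum}
\end{lemma}

\begin{proof}
Call a module \emph{torsion} if each of its finite subobjects is annihilated by a non-zero ideal. Since $R$ is prime, it has no torsion, and the torsion modules form a localizing subcategory. This subcategory is stable under the functors $X\otimes-$, which therefore induce exact functors on the quotient category $\mathcal{G}$. The image $U$ of $R$ in $\mathcal{G}$ is simple because $R/I$ is torsion for all $I\neq0$. For finite $X$ we have
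\[
\Hom_{\mathcal{G}}(X\otimes U,U)=\varinjlim_{I\neq0}\Hom_R(X\otimes I,R).
\]
Let $K$ be the division algebra $\End_{\mathcal{G}}(U)$. By commutativity, module maps $a:I\to R$ and $b:J\to R$ are also left linear. Hence $ab$ and $ba$ both become $m\circ(a\otimes b)$ when composed with $I\otimes J\to IJ$. So $K$ is a field.

Let $V$ be the $K$-span of $\Hom(P,R)$ in $\Hom_{\mathcal{G}}(P\otimes U,U)$. We claim that $V$ is finite-dimensional. Let $f_1,\dots,f_n:P\to R$ be linearly independent over $K$. As $U$ is simple, they define an epimorphism $P\otimes U\to U^{\oplus n}$. Iterating it, we get an epimorphism $P^{\otimes n}\otimes U\to U^{\oplus n^n}$ whose components are the products $f_{i_1}\cdots f_{i_n}:P^{\otimes n}\to R$. These products are therefore linearly independent. Since $R$ is commutative, precomposition with a braid permutes the factors of $f_1\cdots f_n$. Consequently
\[
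n!\le\dim\End(P^{\otimes n})\le\operatorname{FPdim}(P)^{2n},
\]
which bounds $n$.

Let $\widehat R$ be the quotient of $R\otimes_kK$ with $\Hom(P,\widehat R)=V$. The kernel is an ideal, because a relation $\sum a_if_i=0$ in $\mathcal{G}$ persists after multiplication with any morphism $P\to R$. The map $R\to\widehat R$ is injective since $R$ has no torsion. If $a\in K$ is represented by a map $I\to R$, then multiplication by $a$ in $\widehat R$ restricts to this map on $I$. This proves (i).

A non-zero element of $V$ stays non-zero on $P\otimes I$ for every $I\neq0$. Clearing denominators, we see that every non-zero ideal of $\widehat R$ meets $R$, so it is not nilpotent. The largest nilpotent ideal of $\widehat R\otimes_K\overline K$ is Galois stable, hence defined over $K$, hence zero. Theorem~\ref{thmexact} gives (ii) over $\overline K$, and projectivity descends to $K$.
\end{proof}

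\begin{theorem}[Hilbert basis theorem]\label{thmhilbert}
Every finitely generated commutative algebra in the ind-completion of a braided finite tensor category of characteristic zero is Noetherian.
\end{theorem}

\begin{proof}
Such an algebra is a quotient of the commutative algebra of braid group coinvariants $\bigoplus_n(X^{\otimes n})_{B_n}$ for some finite $X$. So we may assume that $R$ is graded and generated by $X$ in degree one. For an ideal $I$, let $\operatorname{in}(I)$ be its graded ideal of leading terms. As usual, $R/I$ is Noetherian if the graded submodules of $P\otimes R/\operatorname{in}(I)$ satisfy the ascending chain condition.

First we show that a graded ideal $I\subset R_+$ is finitely generated if $R/I$ is Noetherian. Write $R/I=T(X)/J$. The kernel of $X\otimes R/I\to R/I$ is $J/(X\otimes J)$, and it is finitely generated. So $J_n=X\otimes J_{n-1}+J_{n-1}\otimes X$ for large $n$. By commutativity, $I_n=I_{n-1}R_1$ for large $n$, as claimed.

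Suppose now that $R$ is not Noetherian. By the previous paragraph, Zorn's lemma applies to the graded ideals with non-Noetherian quotient. We may therefore assume that every proper graded quotient of $R$ is Noetherian. Then so is every proper quotient.

The algebra $R$ is now prime. Otherwise, taking leading terms, we find non-zero graded ideals with $IJ=0$. Then $P\otimes I$ is a finitely generated $R/J$-module, and so it is Noetherian. Since $P\otimes R/I$ is Noetherian too, this is a contradiction.

Choose $\widehat R$ as in Lemma~\ref{lemmaclosure}. Let $M_0\subset P\otimes R$ be any submodule, and put $M=P\otimes M_0$ and $F=P\otimes P\otimes R$. By part (ii) of the lemma, there is an $\widehat R$-linear projection $e$ of $FK=P\otimes P\otimes\widehat R$ onto $MK$. Since $MK$ is finite over $K$, we have $MK=M'K$ for a finitely generated submodule $M'\subset M$. As $F$ is finitely generated, part (i) yields a non-zero ideal $I$ with $e(F)I\subset M'$. Then
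\[
M\cap FI=e(M\cap FI)\subset e(F)I\subset M'.
\]
The module $M/(M\cap FI)\subset F/FI$ is finitely generated because $R/I$ is Noetherian. So $M$ is finitely generated, and so is its quotient $M_0$. Thus $R$ is Noetherian after all.
\end{proof}

\begin{corollary}\label{cornoether}
Let $R$ be a finitely generated commutative algebra.
\begin{pnum}
\item For ideals $J$ and $\fm$, we have $J\cap\fm^n\subset J\fm$ for large $n$.
\item The algebra $\Lambda(R)$ is finitely generated, is right Noetherian and satisfies a polynomial identity. Simple $R$-modules are finite and have maximal annihilators. The quotients $R/\fm^n$ are finite for all maximal ideals $\fm$.
\end{pnum}
Suppose moreover that $R$ is graded with $R_0=\one$, and let $M$ be a finitely generated graded module.
\begin{enumerate}[label=\textup{(\roman*)},start=3]
\item The multiplicity of each simple object in $M_g$ agrees for large $g$ with a quasi-polynomial.
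\item If $M$ is not finite, it has a simple subquotient that is not annihilated by $R_+$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Apply Theorem~\ref{thmhilbert} to the Rees algebra $\bigoplus_n\fm^n$ and its ideal $\bigoplus_nJ\cap\fm^n$.

(ii) If $X$ generates $R$, then the morphisms $P\to P\otimes(\one\oplus X)$ generate $\Lambda=\Lambda(R)$, because $P\otimes X$ is a summand of a sum of copies of $P$. For prime $R$, the algebra $\Lambda$ embeds into the finite-dimensional $K$-algebra $\Lambda(\widehat R)$, so it satisfies a polynomial identity. In general, some finite product of prime ideals of $R$ is zero, and we multiply the corresponding identities.

Simple modules over a finitely generated algebra with a polynomial identity are finite-dimensional \cite[Chapter~13]{MR}. The annihilator $\fm$ of a simple module $N$ is prime, and $R/\fm$ embeds into $N^\vee\otimes N$. So $R/\fm$ is finite and prime, hence simple. Finally, for maximal $\fm$ the module $R/\fm$ is simple, hence finite, and each $\fm^i/\fm^{i+1}$ is finitely generated over it.

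For the last two parts, let $\fq\subset\Lambda$ be a graded prime ideal of infinite codimension. In a prime ring with a polynomial identity, every non-zero ideal meets the center \cite[Chapter~13]{MR}. So $\Lambda/\fq$ has a non-zero homogeneous central element $z$ of positive degree.

(iii) We show by Noetherian induction on the annihilator $\fq\subset\Lambda$ of $M$ that the generating series of the multiplicities are rational with denominators $\prod_i(1-t^{n_i})$. By filtering $M$, we may assume that $\fq$ is prime. If $\fq$ has finite codimension, then $M$ is finite. Otherwise the induction hypothesis applies to the kernel and the cokernel of $z:M\to M$, and the claim follows.

(iv) Choose an infinite graded subquotient $M'$ whose annihilator $\fq\subset\Lambda$ is as large as possible. Then $\fq$ is prime and has infinite codimension. No power of $z$ annihilates the finitely generated graded module $M'$, so $M'/M'(z-1)\neq0$. Any simple quotient of this module will do.
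\end{proof}

\section{The algebra of coinvariants}

From now on $\cB=Z(\cC)$ for a spherical finite tensor category $\cC$, and $\theta$ denotes the twist. Up to the end of Section~\ref{secclass}, everything applies equally after extending scalars from $\mathbb{C}$ to an algebraically closed field. Put $\Bs=\cB\boxtimes\svect$, with twist $\theta\boxtimes\id$ and parity shift $\Pi$. We write $\Hom^{\mathsf{s}}(X,Y)=\Hom(X\oplus\Pi X,Y)$.

Let $i_X:X^\vee\otimes X\to\bA$ be the structure maps of the coend, and let $\delta_X:X\to X\otimes\bA$ be their transposes. We recall the properties of Lyubashenko's construction \cite{Lyu,KL} that we need. For a Drinfeld center all actions are linear rather than projective, by the string-net description \cite[Theorem~7.1]{MSWY}.

\begin{enumerate}[label=(M\arabic*)]
\item The group $\Gamma_g$ acts on the object $\bA^{\otimes g}$, compatibly with boundary connected sums. The exchange of two adjacent summands acts by the braiding, and the boundary Dehn twist acts by $\theta$.

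\item Cutting the handles along their meridians gives a planar surface. Its holes correspond to the factors of $X_1^\vee\otimes X_1\otimes\dots\otimes X_g^\vee\otimes X_g$. The Dehn twist around consecutive holes acts by the twist of their tensor product. By \cite{Waj}, $\Gamma_g$ is generated by the $g$ copies of $\Gamma_1$ and the twists around the pairs $X_j,X_{j+1}^\vee$.

\item The surface $\Sigma_{1,1}$ with a further boundary circle labeled by $Z$ gives the object $\bA\otimes Z$. Pushing this circle along the meridian and the longitude defines automorphisms $\mu$ and $\lambda$ of $\bA\otimes Z$, natural in $Z$. To describe them, identify a morphism $h:\bA\otimes Z\to N$ with the family $(\id\otimes h)(\delta_X\otimes\id):X\otimes Z\to X\otimes N$. Then $\mu$ precomposes with the double braiding $c^2_{X,Z}$, while $\lambda$ replaces $\delta_X\otimes\id$ by $\delta_{X\otimes Z}$ followed by a crossing $Z\otimes\bA\to\bA\otimes Z$.

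The group $\Gamma_1$ normalizes the group generated by $\mu$, $\lambda$ and $\theta_Z$. It contains an element $\sigma$ that takes the meridian to the longitude and satisfies $\sigma\mu\sigma^{-1}=\lambda^{\pm1}$. Algebraically, this is the fact that the Fourier transform exchanges product and convolution \cite{LM}.
\end{enumerate}

\begin{definition}
The \emph{algebra of coinvariants} is $R=\bigoplus_{g\ge0}R_g$, where $R_g$ is the largest quotient of $\bA^{\otimes g}$ on which $\Gamma_g$ acts trivially.
\end{definition}

By (M1), $R$ is a commutative algebra with trivial twist, generated in degree one. By construction,
\begin{equation}\label{eqninv}
\fF_g(X)^{\Gamma_g}=\Hom_\cB(R_g,X).
\end{equation}

We now express the relations in $R$ in terms of modules. Let $A$ be any commutative algebra with trivial twist in the ind-completion of $\Bs$, and write $\Phi X=X\otimes A$. We turn right modules into bimodules using the inverse of the crossing in (M3). A module is local if and only if its twist is $A$-linear. We call a module \emph{trivial} if it is a quotient of a sum of copies of $A$ and $\Pi A$. Trivial modules have trivial twist, and their double braiding with any local module is the identity.

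A morphism $\varphi:\bA\to A$ is the same as a family of module maps
\[
\psi_X\in\End_A(\Phi X),\qquad\psi_X|_X=(\id\otimes\varphi)\circ\delta_X,
\]
that is natural in $X\in\cB$. We extend it to $\Bs$ by $\psi_{\Pi X}=\Pi\psi_X$, and we put $M_X=\im\psi_X$. Each $M_X$ is a quotient of a sum of copies of $M_P$ and $\Pi M_P$.

Let $f:Z\to N$ be a morphism into an $A$-module, which we also regard as a module map $\Phi Z\to N$. By (M3), the product $\bA\otimes Z\to N$ of $\varphi$ and $f$ is fixed by $\mu$, respectively by $\lambda$, if and only if for all $X$
\begin{align}
(\psi_X\otimes_Af)\circ\Phi(c^2_{X,Z})&=\psi_X\otimes_Af,\tag{$\mu$}\\
(\id\otimes_Af)\circ\psi_{X\otimes Z}&=\psi_X\otimes_Af.\tag{$\lambda$}
\end{align}
Let $W(A)$ be the space of those $\varphi$ for which $f=\id_A$ satisfies both conditions.

\begin{lemma}\label{lemmapush}
\begin{pnum}
\item The map $\id_A$ satisfies $(\mu)$ if and only if all $M_X$ are local. It satisfies $(\lambda)$ if and only if $\psi$ extends to a natural endomorphism of the identity functor on $A$-modules. The space $W(A)$ is stable under $\Gamma_1$.
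\item A morphism satisfies $(\mu)$ for $\varphi$ if and only if it satisfies $(\lambda)$ for $\varphi\sigma^{-1}$.
\item If all $M_X$ are trivial, then every morphism into a local module satisfies $(\mu)$.
\end{pnum}
\end{lemma}

\begin{proof}
(i) Let $q:\Phi X\to M_X$ be the projection. Since $\theta_A=\id$, condition $(\mu)$ for $\id_A$ reads
\begin{equation}\label{eqntwist}
\theta_{M_X}\circ q=q\circ\Phi(\theta_X).
\end{equation}
Both sides agree on $X$, so this holds exactly if $\theta_{M_X}$ is $A$-linear.

Condition $(\lambda)$ for $\id_A$ says that $\psi$ commutes with the action maps $\Phi(X\otimes A)\to\Phi X$. Every map of free modules is a map $\Phi(h)$ followed by an action map. So $(\lambda)$ means that $\psi$ is natural on free modules, and then it extends uniquely to all modules. The stability of $W(A)$ follows from (M3).

(ii) This is the relation $\sigma\mu\sigma^{-1}=\lambda^{\pm1}$.

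(iii) The map $\psi_X\otimes_Af$ factors through $M_X\otimes_AN$, on which the double braiding is the identity.
\end{proof}

\begin{lemma}\label{lemmaquot}
Let $A$ be a quotient of $R$, and let $\varphi:\bA\to R_1\to A$ be the canonical map. Then $\varphi$ lies in $W(A)$, all $M_X$ have trivial twist, and each $\psi_Y:Y\to\Phi Y$ satisfies $(\mu)$ and $(\lambda)$.
\end{lemma}

\begin{proof}
Pushing a summand $\Sigma_{h,1}$ around a further handle is an element of $\Gamma_{1+h}$. So the maps $\bA^{\otimes h}\to A$ satisfy $(\mu)$ and $(\lambda)$. They are jointly surjective, and hence $\varphi\in W(A)$. Invariance under the meridian twist gives $\psi_X\Phi(\theta_X)=\psi_X$, so $\theta_{M_X}=\id$ by \eqref{eqntwist}. Finally, pushing the foot labeled $Y$ of a second handle around the first handle is an element of $\Gamma_2$. This gives the last statement.
\end{proof}

For $\varphi\in W(A)$, condition $(\lambda)$ for the identity of a module $N$ becomes
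\begin{equation}\label{eqnslide}
\psi_{F\otimes_AN}=\psi_F\otimes_A\id_N\qquad\text{for all free modules $F$.}
\end{equation}
By naturality, it then also holds for projective $F$. To measure its failure, put $G=\Phi P$ and let
\[
\kappa_N:G^\vee\otimes_AG\otimes_AN\longrightarrow N
\]
be the transpose of $\psi_{G\otimes_AN}-\psi_G\otimes_A\id_N$. Then $\coker\kappa_N$ is the largest quotient of $N$ that satisfies \eqref{eqnslide}. If all $\psi_Y$ satisfy $(\lambda)$, then
\begin{equation}\label{eqncomplex}
\psi_F\circ\kappa_F=0\qquad\text{for all projective modules $F$.}
\end{equation}

\section{Lagrangian families and their correlators}

\begin{definition}\label{deffamily}
A \emph{Lagrangian superalgebra} is a finite simple commutative algebra $L$ in $\Bs$ with trivial twist whose local modules are all trivial.

Let $S$ be a finite-dimensional local supercommutative algebra with maximal ideal $\fm_S$. A \emph{Lagrangian family} over $S$ consists of
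\begin{itemize}
\item a finite commutative $S$-algebra $\bL$ in $\Bs$ with trivial twist which is flat over $S$ and whose closed fiber $\bL/\fm_S\bL$ is a Lagrangian superalgebra;
\item an element $\varphi\in W(\bL)$, non-zero on the closed fiber, such that $\psi_F$ factors through a sum of copies of $\bL$ and $\Pi\bL$ for each finite projective module $F$.
\end{itemize}
Its \emph{correlators} are the products $\Cor^\bL_g=\varphi^g:\bA^{\otimes g}\to\bL$.
\end{definition}

For a finite simple commutative algebra $L$, the space $\Hom^{\mathsf{s}}(\one,L)$ is spanned by the unit, since an odd element would generate a nilpotent ideal. So $L$ and $\Pi L$ are non-isomorphic simple modules, and the trivial modules are their direct sums. The next lemma shows that $\psi$ is the map from the top to the socle of the projective cover of the unit.

\begin{lemma}\label{lemmanormal}
Let $\bL$ be a finite commutative algebra with trivial twist, and let $\fn$ be a nilpotent ideal such that $L=\bL/\fn$ is Lagrangian. Let $\varphi\in W(\bL)$ be non-zero modulo $\fn$, and let $\pi:\bP\to\bL$ be the projective cover of the module $\bL$.
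\begin{pnum}
\item For a finite projective $L$-module $F$, the cokernel of $\kappa_F$ is the largest trivial quotient of $F$, and $\ker\psi_F=\im\kappa_F$.
\item Suppose that all $\psi_Y$ satisfy $(\lambda)$. Then $\psi$ vanishes on all indecomposable projective $\bL$-modules other than $\bP$ and $\Pi\bP$. Moreover $\psi_\bP=\iota\pi$ for a map $\iota:\bL\to\bP$ such that $\iota\otimes_\bL\id_N$ is injective for every module $N$.
\end{pnum}
\end{lemma}

\begin{proof}
(i) The image of $\psi$ on any $L$-module is local, hence trivial. Trivial modules satisfy \eqref{eqnslide}. Conversely, if $N$ satisfies \eqref{eqnslide}, then $M_P\otimes_LN=\im\psi_{G\otimes_LN}$ is trivial. As $M_P$ is trivial and non-zero, $N$ is trivial. This identifies the cokernel.

It also follows that $\psi$ vanishes on the projective covers of the non-trivial simple modules. Since $\psi\neq0$, its images on the projective covers of $L$ and $\Pi L$ are exactly $L$ and $\Pi L$. So $\ker\psi_F=\im\kappa_F$.

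(ii) By \eqref{eqncomplex}, $\psi_F$ factors through $\coker\kappa_F$. If $F$ is the projective cover of a non-trivial simple module, this cokernel vanishes modulo $\fn$ by (i), and so it vanishes.

For $F=\bP$, the map $\pi$ induces a surjection $C=\coker\kappa_\bP\to\bL$ that is an isomorphism modulo $\fn$. Let $C'$ be its kernel. Tensoring $C'\to C\to\bL\to0$ with $\fn$ shows that $C'\cap C\fn=C'\fn$. Hence $C'=C'\fn$, and so $C'=0$. This gives $\psi_\bP=\iota\pi$.

Modulo $\fn$ the map $\iota$ is non-zero, hence injective. So $P\otimes\iota$ is a map of projective modules whose reduction is split injective by Theorem~\ref{thmexact}. It is then split injective itself. As $P\otimes-$ is exact and faithful, the last claim follows.
\end{proof}

\begin{proposition}\label{propinvariance}
The correlators of a Lagrangian family are $\Gamma_g$-invariant, so they define an algebra map $R\to\bL$. The morphism $\varphi$ is determined by $\bL$ up to a unit of $S$.
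\end{proposition}

\begin{proof}
The modules $M_X$ are trivial, so the meridian twist fixes $\varphi$. Consider $\varphi'=\varphi\sigma^{-1}$, with associated family $\psi'$. It lies in $W(\bL)$, so the images of the $\psi'_Y$ are local. By Lemma~\ref{lemmapush} (iii) and (ii), the $\psi'_Y$ satisfy $(\lambda)$ for $\varphi'$. By Lemma~\ref{lemmanormal}, their images are trivial. So the meridian twist fixes $\varphi'$ too. Thus $\varphi$ is fixed by the twists along two curves that meet once, and these generate $\Gamma_1$.

It remains to treat the other generators in (M2). For projective $X$, the factorization of $\psi_X$ writes $\varphi\circ i_X$ as a sum of products of two morphisms, one from $X^\vee$ and one from $X$, with values in $\bL$ or $\Pi\bL$. Hence $\varphi^2\circ(i_X\otimes i_Y)$ is a sum of products of four such morphisms, for projective $X$ and $Y$. The product of the middle two absorbs $\theta_{X\otimes Y^\vee}$ because $\bL$ has trivial twist. Since $i_P$ is surjective, invariance follows.

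The $\psi_Y$ have trivial images, so they satisfy $(\lambda)$. By Lemma~\ref{lemmanormal}, $\varphi$ is then determined by $\iota\in\Hom^{\mathsf{s}}(\bL,\bP)$. By flatness, $\bP$ has a filtration with $\dim S$ layers, each an indecomposable projective module over the closed fiber. These have simple socles, so $\dim\Hom^{\mathsf{s}}(\bL,\bP)\le\dim S$. As $\iota$ is injective, this space is $S\iota$.
\end{proof}

\begin{proposition}\label{propexistence}
For every Lagrangian superalgebra $L$, the space $W(L)$ is one-dimensional. Each of its non-zero elements makes $L$ a Lagrangian family over the ground field.
\end{proposition}

\begin{proof}
The projective cover $\bP$ of $L$ is injective and has a simple socle $\alpha$ \cite{EO}. Consider the functors $F\mapsto\Hom_L(F,L)^*$ and $F\mapsto\Hom_L(\alpha,F)$ on finite projective modules. Both are one-dimensional on $\bP$ and vanish on the other indecomposable projectives, so they are isomorphic. For $F=\Phi X$ we obtain
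\[
\Hom(X,L)^*\cong\Hom(X^\vee,\alpha^\vee),
\]
naturally in projective $X\in\Bs$; here $\alpha^\vee$ is the dual of $\alpha$ as a module. The twist $\theta_X$ acts trivially on the left. Since $(\theta_X)^\vee=\theta_{X^\vee}$, the module $\alpha^\vee$ has trivial twist. It is therefore local, and $\alpha$ is $L$ or $\Pi L$.

Suppose that $\alpha=L$. Let $\psi$ be $\bP\to L\to\bP$ on $\bP$, the parity shift of this map on $\Pi\bP$, and zero on the other indecomposable projectives. This is natural, because it is annihilated on both sides by all non-invertible maps between indecomposable projectives. It defines a non-zero element of $W(L)$. By the proof of Lemma~\ref{lemmanormal} (i), every element of $W(L)$ is a multiple of it.

Suppose that $\alpha=\Pi L$. The same construction gives a non-zero morphism $\varphi:\bA\to\Pi L$. It spans the odd analogue of $W(L)$, which is again stable under $\Gamma_1$. The meridian twist fixes $\varphi$ and normally generates $\Gamma_1$, so $\Gamma_1$ fixes $\varphi$. As in Proposition~\ref{propinvariance}, $\varphi^2$ is then fixed by $\Gamma_2$, in particular by the braiding of the two handles. But this braiding multiplies the square of an odd morphism by $-1$. So $\varphi^2=0$, and the image of $\varphi$ generates a non-zero nilpotent ideal of $L$. This is impossible.
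\end{proof}

\section{Classification of the invariant vectors}\label{secclass}

We first find the points of $R$ and then their infinitesimal neighborhoods.

\begin{proposition}\label{proppoints}
Sending $(L,\varphi)$ to the kernel of $R\to L$ is a bijection between
\begin{pnum}
\item isomorphism classes of pairs of a Lagrangian superalgebra $L$ and a non-zero $\varphi\in W(L)$;
\item maximal ideals of $R$ other than $R_+$.
\end{pnum}
\end{proposition}

\begin{proof}
A subalgebra of $L$ is finite and prime, hence simple. So the kernel is a maximal ideal, and it differs from $R_+$.

Conversely, let $\fm\neq R_+$ be maximal and put $A_0=R/\fm$. This is a finite simple algebra, so its finite modules form a finite tensor category. Put $Q_0=\im\psi_P\neq0$. By Lemma~\ref{lemmaquot}, $Q_0$ is local and has trivial twist. Since $Q_0\otimes_{A_0}Q_0$ embeds into $\Phi P\otimes_{A_0}\Phi P$, condition $(\mu)$ for $\psi_P$ shows that its double braiding is the identity.

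Let $\cE$ be the category generated by $Q_0$ and $\Pi A_0$ under tensor products, duals, sums and subquotients. It is a symmetric finite tensor category of local modules. On $\cE$ the twist is monoidal, and it is trivial on the generators, so it is trivial. By Deligne's theorem \cite{Del}, $\cE$ has a fiber functor to $\svect$ that commutes with $\Pi$, and this functor is unique up to isomorphism. It identifies $\cE$ with the representations of a finite supergroup.

Let $L\in\cE$ be the algebra of functions on this supergroup. It is a commutative algebra in $\Bs$ with trivial twist that contains $A_0$. It is simple because its ideals lie in $\cE$. Moreover $Q_0\otimes_{A_0}L\cong V\otimes L$, where $V$ is the super vector space underlying $Q_0$. Since $Q_0$ is a faithful representation of a finite supergroup, we note for later use that
\begin{equation}\label{eqngenerate}
\text{the matrix coefficients } Q_0\otimes V^*\to L\text{ generate $L$ as an $A_0$-algebra.}
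\end{equation}

Over $L$, all modules $M_X$ are trivial, and $\varphi$ is fixed by $\sigma$. By Lemma~\ref{lemmapush}, we have $\varphi\in W(L)$, and every local $L$-module $N$ satisfies \eqref{eqnslide}. So $V\otimes N=\im\psi_{G\otimes_LN}$ is trivial, and hence so is $N$. Thus $L$ is Lagrangian.

Finally, let $(L',\varphi)$ be any pair with kernel $\fm$. Condition $(\lambda)$ for $\id_{L'}$ says that $L'$ satisfies \eqref{eqnslide} as an $A_0$-module. So $Q_0\otimes_{A_0}L'$ is an image of $\psi$ and lies in $\cE$. Then $L'\subset Q_0^\vee\otimes_{A_0}Q_0\otimes_{A_0}L'$ lies in $\cE$ as well. Now $Q_0$, and with it every object of $\cE$, becomes trivial over $L'$. So $-\otimes_{A_0}L'$ is a fiber functor on $\cE$ whose right adjoint sends the unit to $L'$. By the uniqueness of fiber functors, $L'\cong L$ as $A_0$-algebras.
\end{proof}

\begin{proposition}\label{propfamilies}
Let $\fm\neq R_+$ be a maximal ideal, and let $I$ be a non-zero ideal of $A=R/\fm^n$. Then there is a Lagrangian family $\bL$ such that $R\to\bL$ factors through $A$ and does not annihilate $I$.
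\end{proposition}

\begin{proof}
We keep $A_0$, $Q_0$, $V$ and $L$ from the previous proof. Put $G=P\otimes A$ and $Q=\im\psi_G$.

\emph{Step 1: The module $Q$ is flat.} By Lemma~\ref{lemmaquot} and \eqref{eqncomplex}, we have a complex of free modules
\[
G^\vee\otimes_AG\otimes_AG\xrightarrow{\ \kappa_G\ }G\xrightarrow{\ \psi_G\ }G .
\]
By Lemma~\ref{lemmanormal} (i), it becomes exact over $L$. Since $-\otimes_{A_0}L$ is exact and faithful, it is already exact over $A_0$.

Put $a=P\otimes\kappa_G$ and $b=P\otimes\psi_G$. By Theorem~\ref{thmexact}, the reductions of $a$ and $b$ modulo $\fm$ have projective images and cokernels. So there are maps $s$ and $t$ of $A$-modules such that $w=as+tb$ is the identity modulo $\fm$. Then $w$ is invertible, and $bw=btb$. Hence $bt$ restricts to an automorphism of the finite module $\im b$. It follows that $\im b=P\otimes Q$ is a direct summand of $P\otimes G$.

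Thus $Q\otimes_A-$ is exact, $Q/Q\fm=Q_0$, and $Q\otimes_AQ$ embeds into $G\otimes_AG$. By Lemma~\ref{lemmaquot}, the module $Q$ has trivial twist, and the double braiding of $Q\otimes_AQ$ is the identity.

\emph{Step 2: Construction of $\bL$.} By Step~1, the symmetric groups act on the tensor powers of $Q\otimes V^*$ over $A$. So we can form
\[
B=\operatorname{Sym}_A(Q\otimes V^*).
\]
This is a finitely generated commutative algebra. It is flat over $A$, since symmetric powers are summands of tensor powers. Both $B$ and $Q\otimes_AB$ have trivial twist. By \eqref{eqngenerate}, there is a surjection $B\to L$; call its kernel $\fn$. By flatness, the ideal $J=IB$ is isomorphic to $I\otimes_AB$, and therefore
\[
J/J\fn\cong(I/I\fm)\otimes_{A_0}L\neq0 .
\]
By Corollary~\ref{cornoether} (i), applied in $\Bs$, there is an $r$ with $J\not\subset\fn^r$. Put $\bL=B/\fn^r$. This algebra is finite, and $A\to\bL$ does not annihilate $I$.

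Over $\bL$, the module $M_P$ is a quotient of $Q\otimes_AB$. So all $M_X$ are local. As $\varphi$ is fixed by $\sigma$, Lemma~\ref{lemmapush} gives $\varphi\in W(\bL)$. The $\psi_Y$ satisfy $(\lambda)$ because they do so over $A$. Hence Lemma~\ref{lemmanormal} (ii) applies, and $\psi$ has the factorization property required in Definition~\ref{deffamily}.

\emph{Step 3: The base of the family.} Now all $M_X$ are trivial, so by Lemma~\ref{lemmapush} every finite local $\bL$-module $N$ satisfies \eqref{eqnslide}. Let $h:F\to N$ be a map from an indecomposable projective module. Lift it along $\pi\otimes\id$ to a map $\tilde h:F\to\bP\otimes_\bL N$. Then
\[
(\iota\otimes\id_N)\circ h=\psi_{\bP\otimes_\bL N}\circ\tilde h=\tilde h\circ\psi_F .
\]
Since $\iota\otimes\id_N$ is injective, $h$ vanishes unless $F$ is $\bP$ or $\Pi\bP$. If $F=\bP$, then $h$ factors through $\pi$. So $N$ is trivial, and its length as a module is $\dim\Hom^{\mathsf{s}}(\one,N)$.

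Put $S=\Hom^{\mathsf{s}}(\one,\bL)$, a finite-dimensional local supercommutative algebra. Taking for $N$ the maximal ideal of $\bL$, we see that this ideal is $\fm_S\bL$. Taking $N=\bL$, we see that $\bL$ has length $\dim S$. So the natural surjections
\[
(\fm_S^i/\fm_S^{i+1})\otimes L\longrightarrow\fm_S^i\bL/\fm_S^{i+1}\bL
\]
are isomorphisms. This means that $\bL$ is flat over $S$ with closed fiber $L$.
\end{proof}

\begin{theorem}[Classification of the invariant vectors]\label{thmmain}
There is a number $g_0$, depending only on $\cC$, with the following property. For $g\ge g_0$ and every projective $X\in\cB$, the $\Gamma_g$-invariant vectors in $\fF_g(X)$ are exactly the finite sums $\sum_i\ell_i\circ\Cor_g^{\bL_i}$ with Lagrangian families $\bL_i$ and morphisms $\ell_i:\bL_i\to X$.
\end{theorem}

\begin{proof}
These sums are invariant by Proposition~\ref{propinvariance}. By Theorem~\ref{thmhilbert}, the sum of all finite graded ideals of $R$ is finite. Choose $g_0$ such that it vanishes in degrees $g\ge g_0$.

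Let $Y\subset R_g$ be a non-zero subobject with $g\ge g_0$. Then the ideal $YR$ is not finite. By Corollary~\ref{cornoether} (iv) and (ii), it contains an ideal $J$ with $J\neq J\fm$ for some maximal ideal $\fm\neq R_+$. By Corollary~\ref{cornoether} (i), we have $J\not\subset\fm^n$ for large $n$, and so $Y\not\subset\fm^n$. Proposition~\ref{propfamilies} now provides a Lagrangian family in which $Y$ has non-zero image.

As $R_g$ has finite length, it follows that the correlators of finitely many families define an embedding $R_g\to\bigoplus_i\bL_i$. Projective objects are injective, so every morphism $R_g\to X$ extends along this embedding. The claim follows from \eqref{eqninv}.
\end{proof}

\section{Polynomial growth and higher cohomology}

Boundary connected sum makes $H^{(q)}=\bigoplus_gH_q(\Gamma_g;\bA^{\otimes g})$ a graded left module over the tensor algebra of $\bA$. The action factors through $R$, since inner automorphisms act trivially on group homology. The next proof follows the pattern of \cite{EVW}, with Theorem~\ref{thmhilbert} in place of a stabilization map.

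\begin{proposition}\label{propfg}
Each $H^{(q)}$ is a finitely generated $R$-module.
\end{proposition}

\begin{proof}
The semi-simplicial set of destabilizations of $\Sigma_{g,1}$ has $\Gamma_g/\Gamma_{g-p}$ as its set of $(p-1)$-simplices. It is $\frac{g-3}{2}$-connected, see \cite{HV} and \cite[Section~5.6]{RWW}. Its augmented chain complex gives a spectral sequence with
\[
E^1_{p,q}=\bA^{\otimes p}\otimes H^{(q)}_{g-p},\qquad p\ge0,
\]
whose abutment vanishes in any fixed total degree for large $g$. Summed over $g$, its $q$-th row is the complex $K_p(M)=\bA^{\otimes p}\otimes M$ for $M=H^{(q)}$. The differential is the alternating sum of the maps that braid one factor $\bA$ to the right and let it act on $M$.

Consider the map $K_p(M)\otimes\bA\to K_{p+1}(M)$ that braids the last factor to the front, with crossings inverse to those in the differential. Use the same crossing to make $M$ a right module. Then $K(M)$ is a complex of right $R$-modules, and the map just described is a null-homotopy for the action of $\bA$. So $R_+$ annihilates the homology of $K(M)$. If $M$ is finitely generated, then so is each homology module by Theorem~\ref{thmhilbert}, and hence each homology module is finite.

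We now use induction on $q$. For large $g$, the groups $E^2_{r,q-r+1}$ with $r\ge2$ vanish by the induction hypothesis. So $E^2_{0,q}=E^\infty_{0,q}=0$. This says that $H^{(q)}$ is generated in bounded degree. Each of its graded pieces is finite, because $\Gamma_g$ has a finite classifying space.
\end{proof}

\begin{theorem}[Polynomial growth]\label{thmgrowth}
For every $q\ge0$ and every projective $X\in\cB$, the dimension of $H^q(\Gamma_g;\fF_g(X))$ agrees for large $g$ with a quasi-polynomial in $g$ of degree at most $d(\cC)$. If $q=0$ and $X$ is a projective generator, the degree is exactly $d(\cC)$.
\end{theorem}

\begin{proof}
Since $X$ is injective, $H^q(\Gamma_g;\fF_g(X))=\Hom(H^{(q)}_g,X)$. Its dimension is a non-negative combination of the multiplicities of the simple objects in $H^{(q)}_g$. All coefficients are positive if $X$ is a generator. By Proposition~\ref{propfg} and Corollary~\ref{cornoether} (iii), this dimension is eventually a quasi-polynomial. Its degree is at most that of the length of $R_g$, which is the degree of $\dim\Lambda_g$ for $\Lambda=\Lambda(R)$. So it remains to show that $\Lambda$ has Gelfand--Kirillov dimension $d(\cC)+1$.

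For a finitely generated right Noetherian algebra with a polynomial identity, this dimension is the maximum of those of the prime quotients \cite{LS}. For a prime quotient, it is the transcendence degree of the center \cite[Chapter~10]{KrL}. The prime ideals are the annihilators of the simple $\Lambda\otimes K$-modules $N$, for algebraically closed fields $K\supset\mathbb{C}$. The fraction field of the center is then generated by the traces of the elements of $\Lambda$ on $N$. Let $K_N\subset K$ be the algebraic closure of this trace field. We have to show that the largest transcendence degree of a field $K_N$ is $d(\cC)+1$.

If $R_+$ annihilates $N$, then $K_N=\mathbb{C}$. Otherwise the annihilator of $N$ in $R\otimes K$ corresponds by Proposition~\ref{proppoints} to a pair $(L,\varphi)$ over $K$, and every pair arises in this way. We claim that $K_N$ is the smallest algebraically closed field of definition of $(L,\varphi)$. Indeed, $N$ and its annihilator are defined over $K_N$. By Proposition~\ref{proppoints}, applied over $K_N$ and over $K$, so is the pair. Conversely, if the pair is defined over an algebraically closed subfield, then so are the image of $R\otimes K$ in $L$ and all simple modules of this image.

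Multiplying $\varphi$ by $x\in K^\times$ multiplies the traces of the elements of $\Lambda_n$ by $x^n$. Since $\Lambda_+$ spans $\End_K(N)$, some homogeneous element of positive degree has non-zero trace. Let $\varphi_0$ be a multiple of $\varphi$ for which this trace is $1$, and let $K_0$ be the smallest algebraically closed field of definition of $(L,\varphi_0)$. By Proposition~\ref{propexistence}, this normalization can be carried out over every algebraically closed field of definition of $L$. So $K_0$ is also the smallest such field for $L$.

For the pair $(L,x\varphi_0)$, the trace field has the same algebraic closure as $K_0(x)$. Its transcendence degree exceeds that of $K_0$ by at most one, and by exactly one if $x$ is transcendental over $K_0$. Now take the supremum over all $L$. There is at least one, namely the canonical Lagrangian algebra of $Z(\cC)$.
\end{proof}

\begin{remark}\label{remexample}
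Let $\cC$ be modular, so that $Z(\cC)\simeq\overline\cC\boxtimes\cC$. For projective labels, orientation reversal dualizes the spaces of conformal blocks \cite{Wref}. So for projective $X\in\cC$, the invariants in $\fF_g(X^\vee\boxtimes X)$ form the commutant of the projective $\Gamma_g$-representation attached to $\cC$ and $X$. Theorem~\ref{thmmain} describes this commutant in large genus. By Theorem~\ref{thmgrowth}, the representation has $O(g^{d(\cC)})$ indecomposable summands.

For the small quantum group of $\mathfrak{sl}_2$ at a root of unity of sufficiently large odd order, $\mathrm{PSL}_2(\mathbb{C})$ acts faithfully on $\cC$ by braided autoequivalences \cite{DEN}. Applying these to one tensor factor of the canonical Lagrangian algebra gives an algebraic family of pairwise non-isomorphic Lagrangian algebras. Hence $d(\cC)>0$, and for a projective generator the dimension of the commutant is unbounded in the genus.
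\end{remark}

\begin{thebibliography}{MSWY}\small

\bibitem[Bar]{Bar} A.~Barbar. Automorphism-weighted ensembles from TQFT gravity. arXiv:2511.04311.

\bibitem[CSZ]{CSZ} K.~Coulembier, M.~Stroi\'nski, T.~Zorman. Simple algebras and exact module categories. arXiv:2501.06629.

\bibitem[DEN]{DEN} A.~Davydov, P.~Etingof, D.~Nikshych. Autoequivalences of tensor categories attached to quantum groups at roots of 1. In \emph{Lie Groups, Geometry, and Representation Theory}, Progr. Math. 326, 2018.

\bibitem[Del]{Del} P.~Deligne. Cat\'egories tensorielles. \emph{Mosc. Math. J.} 2, 2002.

\bibitem[DS]{DS} A.~Dymarsky, A.~Shapere. TQFT gravity and ensemble holography. arXiv:2405.20366.

\bibitem[DSPS]{DSPS} C.~Douglas, C.~Schommer-Pries, N.~Snyder. Dualizable tensor categories. \emph{Mem. Amer. Math. Soc.} 268, 2020.

\bibitem[DT]{DT} N.~Dunfield, W.~Thurston. Finite covers of random 3-manifolds. \emph{Invent. Math.} 166, 2006.

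\bibitem[EO]{EO} P.~Etingof, V.~Ostrik. Finite tensor categories. \emph{Mosc. Math. J.} 4, 2004.

\bibitem[EP]{EP} P.~Etingof, D.~Penneys. Rigidity of non-negligible objects of moderate growth in semisimple braided categories. arXiv:2412.17681.

\bibitem[EVW]{EVW} J.~Ellenberg, A.~Venkatesh, C.~Westerland. Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields. \emph{Ann. of Math.} 183, 2016.

\bibitem[FRS]{FRS} J.~Fuchs, I.~Runkel, C.~Schweigert. TFT construction of RCFT correlators I: Partition functions. \emph{Nucl. Phys. B} 646, 2002.

\bibitem[FS]{FS} J.~Fuchs, C.~Schweigert. Consistent systems of correlators in non-semisimple conformal field theory. \emph{Adv. Math.} 307, 2017.

\bibitem[HV]{HV} A.~Hatcher, K.~Vogtmann. Tethers and homology stability for surfaces. \emph{Algebr. Geom. Topol.} 17, 2017.

\bibitem[KL]{KL} T.~Kerler, V.~Lyubashenko. \emph{Non-Semisimple Topological Quantum Field Theories for 3-Manifolds with Corners}. Lecture Notes in Math. 1765, 2001.

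\bibitem[KR]{KR} L.~Kong, I.~Runkel. Cardy algebras and sewing constraints, I. \emph{Comm. Math. Phys.} 292, 2009.

\bibitem[KrL]{KrL} G.~Krause, T.~Lenagan. \emph{Growth of Algebras and Gelfand--Kirillov Dimension}. Grad. Stud. Math. 22, 2000.

\bibitem[Liv]{Liv} C.~Livingston. Stabilizing surface symmetries. \emph{Michigan Math. J.} 32, 1985.

\bibitem[LM]{LM} V.~Lyubashenko, S.~Majid. Braided groups and quantum Fourier transform. \emph{J. Algebra} 166, 1994.

\bibitem[LS]{LS} M.~Lorenz, L.~Small. On the Gelfand--Kirillov dimension of Noetherian PI-algebras. \emph{Contemp. Math.} 13, 1982.

\bibitem[Lyu]{Lyu} V.~Lyubashenko. Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity. \emph{Comm. Math. Phys.} 172, 1995.

\bibitem[Mar]{Mar} W.~Martindale. Prime rings satisfying a generalized polynomial identity. \emph{J. Algebra} 12, 1969.

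\bibitem[MR]{MR} J.~McConnell, J.~Robson. \emph{Noncommutative Noetherian Rings}. Grad. Stud. Math. 30, 2001.

\bibitem[MSWY]{MSWY} L.~M\"uller, C.~Schweigert, L.~Woike, Y.~Yang. The Lyubashenko modular functor for Drinfeld centers via non-semisimple string-nets. arXiv:2312.14010.

\bibitem[MW]{MW} L.~M\"uller, L.~Woike. Categorified open topological field theories. arXiv:2406.11605.

\bibitem[RWW]{RWW} O.~Randal-Williams, N.~Wahl. Homological stability for automorphism groups. \emph{Adv. Math.} 318, 2017.

\bibitem[Shi]{Shi} K.~Shimizu. Ribbon structures of the Drinfeld center of a finite tensor category. \emph{Kodai Math. J.} 46, 2023.

\bibitem[SY1]{SY1} K.~Shimizu, H.~Yadav. Commutative algebras in braided monoidal categories and rigidity. arXiv:2409.14618.

\bibitem[SY2]{SY2} K.~Shimizu, H.~Yadav. Lagrangian algebras and Brauer--Picard groupoids of finite tensor categories. arXiv:2611.40776.

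\bibitem[Ven]{Ven} S.~Venkatesh. Hilbert basis theorem and finite generation of invariants in symmetric tensor categories in positive characteristic. \emph{Int. Math. Res. Not.}, 2016.

\bibitem[Waj]{Waj} B.~Wajnryb. A simple presentation for the mapping class group of an orientable surface. \emph{Israel J. Math.} 45, 1983.

\bibitem[Wo1]{Wcor} L.~Woike. The construction of correlators in finite rigid logarithmic conformal field theory. Preprint, 2025.

\bibitem[Wo2]{Wref} L.~Woike. Reflection equivariance and the Heisenberg picture for spaces of conformal blocks. Preprint, 2025.

\end{thebibliography}

\end{document}
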